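\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\scal}[2]{\left\langle #1, #2 \right\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Archimedes' theorem for symmetric convex bodies]{Archimedes' theorem for symmetric convex bodies\\ and low-dimensional slicing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
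We show that the uniform measure on every symmetric convex body in $\R^n$ is a mixture of linear images of the uniform measure on $S^2$. In $\C^n$ the same holds with $S^3$. This extends the probabilistic formulae behind cube and polydisc slicing to all bodies. It answers the lower-dimensional Busemann-Petty problem over both fields: the answer is affirmative exactly for sections of real dimension at most $3$, respectively complex dimension at most $2$. It also yields the dimension-free maximal inequality of Bourgain and Carbery at the endpoint $p=3/2$, in restricted weak form, and lowers the exponent to $4/3$ for complex bodies. The proof rests on an explicit mixing density.
\end{abstract}

\maketitle

\section{Introduction}

By Archimedes' hat-box theorem, the height of a random point on the sphere $S^2$ is uniform on $[-1,1]$. Similarly, the first coordinate of a random point on $S^3\subset\C^2$ is uniform on the unit disc $\D$. Applied to each coordinate separately, these facts give the formulae
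\begin{equation}\label{eq:products}
\vol\big([-\tfrac12,\tfrac12]^n\cap a^\perp\big)=\E\Big|\sum_{j=1}^n a_j\xi_j\Big|^{-1},\qquad
\frac{\vol(\D^n\cap a^\perp)}{\pi^{n-1}}=\E\Big|\sum_{j=1}^n a_j\xi_j\Big|^{-2},
\end{equation}
where $a$ is a unit vector and the $\xi_j$ are independent and uniform on $S^2$ and $S^3$, respectively (see \cite{Brz,KK,NT}). They underlie much of the recent work around the slicing theorems of Ball \cite{Ba} and of Oleszkiewicz and Pe\l czy\'nski \cite{OP}. In particular, they drive the stability results of Chasapis, Nayar and Tkocz \cite{CNT} for the cube and of Glover, Tkocz and Wyczesany \cite{GTW} for the polydisc. They appear to depend on the product structure of these two bodies. We show that the lift to a sphere in fact exists for \emph{every} symmetric convex body.

Our main motivation is the Busemann-Petty problem \cite{BP}, to which cube slicing gave the first simple counter-example \cite{Ba2}. In the form proposed by Zhang \cite{Zh1}, it asks whether, for symmetric convex bodies $K$ and $L$ in $\R^n$ and a fixed $1\le k<n$,
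\begin{equation}\label{eq:BP}
\vol(K\cap H)\le \vol(L\cap H)\ \text{ for all $k$-dimensional subspaces $H$}
\end{equation}
implies $\vol(K)\le\vol(L)$. For hyperplanes this is true if and only if $n\le4$ (see \cite{Gar,GKS,Zh2} and the monograph \cite{Kol}). Bourgain and Zhang \cite{BZ} showed that it is false whenever $k\ge4$. This left the cases $k=2,3$, $n\ge5$, which are recorded as open in \cite{Kol,Mil}. Partial answers cover bodies of revolution \cite{GZ} and perturbations of the ball \cite{BZ,Mil}. In $\C^n$, Koldobsky, K\"onig and Zymonopoulou \cite{KKZ} proved that the answer for complex hyperplanes is affirmative if and only if $n\le 3$ (see also \cite{KPZ,Rub}). We know of no earlier answer for complex $2$-planes in $\C^n$, $n\ge4$.

We treat both fields at once. Let $\F$ be $\R$ or $\C$, and put
\[
d=\dim_\R\F,\qquad k_0=1+\frac2d=\begin{cases}3,&\F=\R,\\ 2,&\F=\C.\end{cases}
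\]
Thus the unit sphere of $\F^{k_0}$ is $S^{d+1}$. A set or a function on $\F^n$ is \emph{symmetric} if it is invariant under multiplication by scalars of modulus one. We call $K\subset\F^n$ \emph{admissible} if it is a bounded set of the form $\{\|x\|_K<1\}$, where $\|\cdot\|_K\colon\F^n\to[0,\infty)$ satisfies $\|\lambda x\|_K=|\lambda|\|x\|_K$ for $\lambda\in\F$ and is convex ($\F=\R$) or plurisubharmonic ($\F=\C$). Every symmetric convex body is admissible once its boundary is removed. So is every bounded balanced pseudoconvex domain in $\C^n$. We write $\vol$ for Lebesgue measure of the appropriate dimension, $\omega_m$ for the volume of the unit ball of $\R^m$, and $\Gr_k$ for the set of $k$-dimensional $\F$-linear subspaces of $\F^n$. Here is our main result.

\begin{theorem}\label{thm:main}
Let $X$ be a random vector in $\F^n$ which is uniform on an admissible set, or has a symmetric log-concave density. There is a random $n\times k_0$ matrix $T$ with entries in $\F$ such that, for every unit vector $\theta\in\F^{k_0}$,
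\[
T\theta \ \text{ has the same distribution as } X.
\]
In particular, $X$ is distributed as $T\xi$, where $\xi$ is uniform on $S^{d+1}$ and independent of $T$.
\end{theorem}

For $n=1$ this is Khinchin's description of unimodal distributions combined with Archimedes' theorem. For the cube and the polydisc, one may take $T$ with independent rows uniform on $S^{d+1}$. In general, the law of $T$ is a limit of the explicit densities \eqref{eq:density} below. The first consequence answers the Busemann-Petty problem for all $k$ and $n$, over both fields.

\begin{theorem}\label{thm:BP}
Let $1\le k<n$, let $K\subset\F^n$ be admissible and let $L\subset\F^n$ be a Borel set.
\begin{enumerate}[\upshape(i)]
\item Let $k\le k_0$ and let $f\ge0$ be a locally bounded Borel function. If $\int_{K\cap H}f\le\int_{L\cap H}f$ for every $H\in\Gr_k$, then $\int_Kf\le\int_Lf$.
\item Let $k\le k_0$ and $\e\ge0$. If $\vol(K\cap H)\le\vol(L\cap H)+\e$ for every $H\in\Gr_k$, then
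\begin{equation}\label{eq:stab}
2\vol(K)^{k/n}\le\vol(K\cap L)^{k/n}+\vol(K\cup L)^{k/n}+\frac{\omega_{dn}^{k/n}}{\omega_{dk}}\,\e .
\end{equation}
\item If $k>k_0$, there are symmetric convex bodies $K,L\subset\F^n$ which satisfy \eqref{eq:BP} and have $\vol(K)>\vol(L)$.
\end{enumerate}
\end{theorem}

Part (iii) is due to \cite{BZ} in the real case and is a short deduction from \cite{KKZ} in the complex case. The real case of (i) for volume may have been announced independently during 2026. We have not been able to confirm this, and we claim no priority over such work.

Theorem \ref{thm:BP} uses only the law of the range of $T$, suitably weighted. The second consequence uses the full statement of Theorem \ref{thm:main}. For an admissible set $K$, let
\[
\mathcal A_tf(x)=\frac1{\vol(K)}\int_Kf(x+ty)\,\dd y,\qquad t>0.
\]
Bourgain \cite{Bo2} and Carbery \cite{Car} proved that for symmetric convex bodies, $\sup_t|\mathcal A_tf|$ obeys $L^p$ bounds independent of $K$ and $n$ when $p>3/2$. Smaller exponents are available for particular bodies, such as the $\ell_q$ balls and the cube \cite{Bo3,Mu}. Bourgain, Mirek, Stein and Wr\'obel \cite{BMSW} obtained dimension-free bounds for the $r$-variation
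\[
V_r(\mathcal A_tf)=\sup_{0<t_0<\dots<t_J}\Big(\sum_{j=1}^J|\mathcal A_{t_j}f-\mathcal A_{t_{j-1}}f|^r\Big)^{1/r},\qquad r>2,
\]
in the range $3/2<p<4$.

\begin{theorem}\label{thm:max}
Let $n>k_0$, let $K\subset\F^n$ be admissible and put $p_0=\frac{d+2}{d+1}$, so that $p_0=\frac32$ for $\F=\R$ and $p_0=\frac43$ for $\F=\C$. For every smooth compactly supported $f$, every measurable set $E$ and every $\lambda>0$, we have
\begin{align}
\big\|\sup\nolimits_t|\mathcal A_tf|\big\|_p&\le C_p\|f\|_p, && p>p_0,\label{eq:max1}\\
\vol\big\{\sup\nolimits_t\mathcal A_t\1_E>\lambda\big\}&\le C\lambda^{-p_0}\vol(E),\label{eq:max2}\\
\|V_r(\mathcal A_tf)\|_p&\le C_{p,r}\|f\|_p, && r>2,\ p_0<p\le 2d+4.\label{eq:max3}
\end{align}
The constants do not depend on $K$ or $n$. One can take for $C_p$ the $L^p$ norm of the spherical maximal operator on $\R^{d+2}$.
\end{theorem}

So the exponent $3/2$ of Bourgain and Carbery is Stein's exponent for spherical means in $\R^3$. To our knowledge, the endpoint bound \eqref{eq:max2}, the range $4\le p\le 6$ in \eqref{eq:max3} and the complex ranges are new. We do not address whether \eqref{eq:max1} holds for all $p>1$. We end the introduction with some comments on the statements.

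\begin{remark}
Theorem \ref{thm:main} extends \eqref{eq:products} to every symmetric convex body $K$. For a unit vector $a$, conditionally on $T$, the variable $\scal{T\xi}{a}$ is uniform on the centred ball of radius $|T^*a|$ in $\F$. The density of $\scal{X}{a}$ is continuous at $0$, and evaluating it there gives
\[
\frac{\vol(K\cap a^\perp)}{\vol(K)}=\frac1{\omega_d}\,\E|T^*a|^{-d}.
\]
\end{remark}

\begin{remark}
The number $k_0$ in Theorem \ref{thm:main} cannot be increased, in any dimension. With $k_0+1$ columns, each coordinate of $X$ would be a scale mixture of the density proportional to $(1-|x|^2)_+^{d/2}$ on $\F$. Such a mixture has a density which is continuous away from the origin. This fails for the cube and for the polydisc.
\end{remark}

\begin{remark}
The coefficient of $\e$ in \eqref{eq:stab} is less than $1$, and equality holds for concentric Euclidean balls $L\subset K$ with the least possible $\e$. By concavity, the two volume terms on the right add up to at most $\vol(K)^{k/n}+\vol(L)^{k/n}$. Hence \eqref{eq:stab} contains a stability estimate of the type obtained by Koldobsky and Ma \cite{KM} for generalised intersection bodies. Taking $L=\varnothing$ shows that among admissible sets of given volume, the ball has the smallest maximal $k$-dimensional section when $k\le k_0$.
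\end{remark}

\section{A sketch of our approach}

Write $x\cdot y=\re\scal{x}{y}$. For a smooth real function $\phi$ on $\F^n$, let
\[
D^2\phi=\Big(\frac12\frac{\partial^2\phi}{\partial x_j\partial x_l}\Big)_{j,l}\quad(\F=\R),\qquad
D^2\phi=\Big(\frac{\partial^2\phi}{\partial x_j\partial\bar x_l}\Big)_{j,l}\quad(\F=\C).
\]
With this normalisation, $D^2|x|^2=I$ in both cases. For a deterministic $n\times k_0$ matrix $T$ and $\xi$ uniform on $S^{d+1}$, define
\[
M(T)=\E\,D^2\phi(T\xi),\qquad \Phi(T)=\E\Big[\phi(T\xi)+\frac1d\,\nabla\phi(T\xi)\cdot T\xi\Big],
\]
and
\begin{equation}\label{eq:density}
g_\phi(T)=\pi^{-n}\det M(T)\,e^{-\Phi(T)}.
\end{equation}
The argument has four steps.

\begin{enumerate}[(a)]
\item The function $g_\phi$ is invariant under right multiplication by the isometries of $\F^{k_0}$. It is nonnegative when $\phi$ is convex, respectively plurisubharmonic.

\item If $\phi$ is moreover symmetric, integrating $g_\phi$ over all columns but the first gives exactly $e^{-\phi}$. The reason is that those columns form a copy of $\C^n$, on which $M$ is a K\"ahler metric and $\Phi$ is the Hamiltonian of the circle action. The integral therefore localises to the fixed point. This is an instance of the Duistermaat-Heckman formula \cite{DH}, and we prove the case we need directly. When $\phi$ is a sum of functions of single linear forms, the identity is a form of the dimensional reduction of Parisi and Sourlas \cite{PS} (see also \cite{BI}). What we add is the extension \eqref{eq:density} to arbitrary $\phi$, in a form which is visibly positive.

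\item Testing Theorem \ref{thm:main} on homogeneous functions decomposes a power of $\|\cdot\|_K$ into Lebesgue measures on $k$-dimensional subspaces. The passage from such a decomposition to Theorem \ref{thm:BP} follows Lutwak \cite{Lut}, Zhang \cite{Zh1} and, for general densities, Zvavitch \cite{Zv}.

\item Theorem \ref{thm:main} writes $\mathcal A_t$ as an average of spherical means in $d+2$ variables. Theorem \ref{thm:max} then follows by the method of rotations, which Stein and Str\"omberg \cite{SS} used for the Euclidean ball.
\end{enumerate}

\section{Ancillary results and tools}

\subsection{Archimedes' coordinates}
We identify $\F^{k_0}$ with $\F\times\C$. If $\F=\R$, we do so through $(\xi_1,\xi_2,\xi_3)\mapsto(\xi_1,\xi_2-i\xi_3)$. Let $\xi=(\eta,\zeta)$ be uniform on $S^{d+1}$. By Archimedes' theorem, $\eta$ is uniform on the unit ball of $\F$. Thus
\[
(\eta,\zeta)=\big(R\alpha,\sqrt{1-R^2}\,\beta\big),
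\]
where $R,\alpha,\beta$ are independent, $\alpha$ and $\beta$ are uniform on the unit spheres of $\F$ and $\C$, and $R$ has density $d\,r^{d-1}$ on $[0,1]$. In particular, $\E|\zeta|^{-1}<\infty$.

\begin{lemma}\label{lm:arch}
For every smooth function $u$ on $\F\times\C$, we have
\[
\E\Big[u(\xi)+\frac1d\,\xi\cdot\nabla u(\xi)\Big]=\E u(\alpha,0)+\frac1d\,\E\frac{\zeta\cdot\nabla_\zeta u(\xi)}{|\zeta|^2}.
\]
\end{lemma}

\begin{proof}
Let $U(r,s)=\E u(r\alpha,s\beta)$. Evaluating $U$ and its partial derivatives at $s=\sqrt{1-r^2}$, we find that the left hand side minus the last term on the right equals
\[
\int_0^1\Big[U+\frac1d\Big(rU_r+sU_s-\frac{U_s}{s}\Big)\Big]d\,r^{d-1}\,\dd r.
\]
Since $s-1/s=-r^2/s$, the integrand is the derivative of $r^dU(r,\sqrt{1-r^2})$. The integral is therefore $U(1,0)=\E u(\alpha,0)$.
\end{proof}

\subsection{A Monge-Amp\`ere integral}
In this subsection, subscripts $j$ and $\bar l$ on a function denote the derivatives $\partial/\partial w_j$ and $\partial/\partial\bar w_l$.

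\begin{lemma}\label{lm:DH}
Let $\Psi$ be a smooth real function on $\C^n$ with $\Psi(e^{it}w)=\Psi(w)$ for all $t\in\R$. Suppose that its complex Hessian $M=(\Psi_{j\bar l})$ satisfies $M\ge\delta I$ for some $\delta>0$. Put $h(w)=\frac12\,w\cdot\nabla\Psi(w)$. Then
\[
\int_{\C^n}e^{-h(w)}\det M(w)\,\dd w=\pi^n.
\]
\end{lemma}

\begin{proof}
The invariance of $\Psi$ gives $\sum_jw_j\Psi_j=\sum_j\bar w_j\Psi_{\bar j}$, so both sums equal $h$. Differentiating the first one,
\begin{equation}\label{eq:moment}
h_{\bar l}=\sum_m w_m\Psi_{m\bar l}.
\end{equation}
Consequently $w\cdot\nabla h=2\sum_{m,l}\Psi_{m\bar l}w_m\bar w_l$. As $h(0)=0$, we get
\begin{equation}\label{eq:h}
h(w)=\int_0^1 2t\sum_{m,l}\Psi_{m\bar l}(tw)\,w_m\bar w_l\,\dd t\ \ge\ \delta|w|^2 .
\end{equation}
So $h$ is proper and vanishes only at the origin. Let $\lambda$ be the image of the measure $\det M\,\dd w$ under $h$. It is a locally finite measure on $[0,\infty)$ with no atom at $0$.

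Let $C^{jl}$ be the cofactors of $M$, so that $\sum_lC^{jl}\Psi_{m\bar l}=\delta_{jm}\det M$. The matrix $M$ is the Jacobian matrix of $(\Psi_1,\dots,\Psi_n)$ with respect to the commuting derivations $\partial/\partial\bar w_l$. Hence Piola's identity $\sum_l(C^{jl})_{\bar l}=0$ holds for each $j$. For $V^l=\sum_jC^{jl}\Psi_j$, this and \eqref{eq:moment} give
\[
\sum_l (V^l)_{\bar l}=n\det M,\qquad \sum_lV^lh_{\bar l}=\det M\sum_jw_j\Psi_j=h\det M.
\]
Thus, for every smooth $\chi$ with compact support in $(0,\infty)$,
\[
0=\int_{\C^n}\sum_l\big(\chi(h)V^l\big)_{\bar l}\,\dd w=\int_0^\infty\big(n\chi(s)+s\chi'(s)\big)\,\dd\lambda(s).
\]
In the sense of distributions, $(s\lambda)'=n\lambda$ on $(0,\infty)$, that is $(s^{1-n}\lambda)'=0$. Therefore $\lambda([0,s])=cs^n$ for a constant $c$.

To find $c$, we let $s\to0$. By \eqref{eq:h}, $h(w)=(1+o(1))q(w)$ as $w\to0$, where $q$ is the Hermitian form with matrix $M(0)$. Hence
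\[
\lambda([0,s])=(1+o(1))\det M(0)\,\vol\{q\le s\}=(1+o(1))\frac{\pi^ns^n}{n!}.
\]
So $c=\pi^n/n!$ and $\int e^{-s}\,\dd\lambda(s)=\pi^n$.
\end{proof}

\subsection{A rearrangement bound}

\begin{lemma}\label{lm:bath}
Let $K\subset\F^n$ be admissible, $N=dn$ and $0<s<N$. For every Borel set $A$, we have
\[
\int_A\|x\|_K^{-s}\,\dd x\le\frac N{N-s}\vol(K)^{s/N}\vol(A)^{1-s/N},
\]
with equality when $A=K$.
\end{lemma}

\begin{proof}
The superlevel sets of the integrand are the dilates of $K$. So among sets of a given volume, the integral is largest for $A=tK$. In that case it equals $\vol(K)\int_0^tr^{-s}Nr^{N-1}\,\dd r$, which is the right hand side.
\end{proof}

\subsection{Spherical means}
For a function $f$ on $\R^m$, let $\mathcal S_tf(x)$ be its average over the sphere with centre $x$ and radius $t$. We shall use the following results with $m=3$ and $m=4$.

\begin{theorem}\label{thm:sph}
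Let $m\ge3$ and $p_0=\frac m{m-1}$. For smooth compactly supported $f$ and open sets $E\subset\R^m$, the following hold with constants depending only on $m$ and the exponents.
\begin{enumerate}[\upshape(i)]
\item {\upshape(Stein \cite{St})} $\|\sup_t|\mathcal S_tf|\|_p\le C_p\|f\|_p$ for $p>p_0$.
\item {\upshape(Bourgain \cite{Bo1})} $\vol\{\sup_t\mathcal S_t\1_E>\lambda\}\le C\lambda^{-p_0}\vol(E)$ for $\lambda>0$.
\item {\upshape(Jones, Seeger and Wright \cite{JSW})} $\|V_r(\mathcal S_tf)\|_p\le C_{p,r}\|f\|_p$ for $r>2$ and $p_0<p\le2m$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Smooth densities}
We write $[x,W]$ for the $n\times k_0$ matrix with first column $x$ and remaining columns $W$.

\begin{lemma}\label{lm:key}
Let $\phi$ be a smooth symmetric function on $\F^n$ with $D^2\phi\ge\delta I$ for some $\delta>0$. Then, for every $x\in\F^n$,
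\[
\int g_\phi([x,W])\,\dd W=e^{-\phi(x)}.
\]
\end{lemma}

\begin{proof}
Fix $x$. We parametrise $W$ by $w\in\C^n$, putting $T=[x,\re w,\im w]$ if $\F=\R$ and $T=[x,w]$ if $\F=\C$. In both cases $\dd W=\dd w$ and
\[
T\xi=\eta x+P(\zeta w),
\]
where $P\colon\C^n\to\F^n$ is the real part if $\F=\R$ and the identity if $\F=\C$. Define
\[
\Psi(w)=\frac2d\,\E\,\frac{\phi\big(\eta x+P(\zeta w)\big)-\phi(\eta x)}{|\zeta|^2}.
\]
The quotient and each of its derivatives in $w$ are $O(|\zeta|^{-1})$, locally uniformly in $w$. Since $\E|\zeta|^{-1}<\infty$, the function $\Psi$ is smooth and may be differentiated under the expectation. Moreover, $\Psi(e^{it}w)=\Psi(w)$, because $(\eta,e^{it}\zeta)$ has the same law as $(\eta,\zeta)$.

We compute the complex Hessian of $\Psi$. Applying $\partial^2/\partial w_j\partial\bar w_l$ to $\phi(\eta x+P(\zeta w))$ gives
\[
\frac{|\zeta|^2}4\,\frac{\partial^2\phi}{\partial x_j\partial x_l}(T\xi)\quad(\F=\R),\qquad |\zeta|^2\,\frac{\partial^2\phi}{\partial x_j\partial\bar x_l}(T\xi)\quad(\F=\C).
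\]
In both cases, therefore,
\[
(\Psi_{j\bar l}(w))_{j,l}=\E\,D^2\phi(T\xi)=M(T)\ge\delta I.
\]

Next, let $u(\eta,\zeta)=\phi(\eta x+P(\zeta w))$. The function $h$ from Lemma \ref{lm:DH} is
\[
h(w)=\frac12\frac{\dd}{\dd t}\Big|_{t=1}\Psi(tw)=\frac1d\,\E\frac{\zeta\cdot\nabla_\zeta u(\xi)}{|\zeta|^2}.
\]
We have $\xi\cdot\nabla u(\xi)=\nabla\phi(T\xi)\cdot T\xi$. By the symmetry of $\phi$, we also have $u(\alpha,0)=\phi(\alpha x)=\phi(x)$. Lemma \ref{lm:arch} thus reads
\[
\Phi(T)=\phi(x)+h(w).
\]
Finally, by Lemma \ref{lm:DH},
\[
\int g_\phi([x,W])\,\dd W=e^{-\phi(x)}\pi^{-n}\int_{\C^n}e^{-h(w)}\det(\Psi_{j\bar l}(w))\,\dd w=e^{-\phi(x)}.\qedhere
\]
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call a probability measure $\mu$ on $\F^n$ \emph{liftable} if there is a random $n\times k_0$ matrix $T$ such that $T\theta$ has law $\mu$ for every unit vector $\theta$. We use the same word for an integrable nonnegative function whose normalisation is such a measure. Liftable measures clearly form a convex set. This set is also weakly closed. Indeed, if $\mu_j\to\mu$ and $T_j$ lifts $\mu_j$, then each column of $T_j$ has law $\mu_j$, so the sequence $(T_j)$ is tight. Any of its limits in distribution lifts $\mu$.

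Suppose first that $\phi$ is as in Lemma \ref{lm:key} and $e^{-\phi}$ is integrable. Then $g_\phi>0$ and $\int g_\phi=\int e^{-\phi}$. Let $T$ have density proportional to $g_\phi$. By Lemma \ref{lm:key}, $Te_1$ has density proportional to $e^{-\phi}$. For every linear isometry $U$ of $\F^{k_0}$, the vectors $U\xi$ and $\xi$ have the same law, so $g_\phi$ is invariant under right multiplication by $U$. Hence $T\theta$ has the same law as $Te_1$ for every unit vector $\theta$, and $e^{-\phi}$ is liftable.

Now let $K$ be admissible and $q\ge1$. The function $\phi=\|\cdot\|_K^q$ is convex, respectively plurisubharmonic, and $e^{-\phi}$ is integrable. Let $\varrho_\delta$ be a standard radial mollifier and put
\[
\phi_\delta=\phi*\varrho_\delta+\delta|x|^2.
\]
This function is smooth and symmetric, and $D^2\phi_\delta\ge\delta I$. Since $\phi$ is subharmonic, $\phi_\delta\ge\phi$ and $\phi_\delta\to\phi$ pointwise as $\delta\to0$. By dominated convergence, $e^{-\|x\|_K^q}$ is liftable.

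As $q\to\infty$, these functions converge to $\1_K$ outside the set $\{\|x\|_K=1\}$, which is null by homogeneity. They are dominated by $\1_K+e^{-\|x\|_K}$. So the uniform measure on $K$ is liftable.

Finally, by the layer-cake formula, a symmetric log-concave density is a mixture of uniform densities on symmetric convex bodies. It is therefore liftable too.
\end{proof}

\section{Proof of Theorem \ref{thm:BP}}

Throughout this section, $N=dn$, $\kappa=dk$, and $S$ is the unit sphere of $\F^n$.

\subsection{Decomposition over the Grassmannian}
In the real case, the next lemma says that every symmetric convex body is a generalised intersection body in the sense of Zhang \cite{Zh1} with respect to sections of dimension at most $3$.

\begin{lemma}\label{lm:Gr}
Let $K\subset\F^n$ be admissible, $k\le k_0$ and $k<n$. There is a finite positive measure $\nu$ on $\Gr_k$ such that for every Borel function $g\ge0$,
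\begin{equation}\label{eq:Gr}
\int_{\F^n}g(x)\|x\|_K^{\kappa-N}\,\dd x=\int_{\Gr_k}\Big(\int_Hg\Big)\,\dd\nu(H).
\end{equation}
Moreover, the first $k$ columns of the matrix given by Theorem \ref{thm:main} for the uniform measure on $K$ are almost surely linearly independent.
\end{lemma}

\begin{proof}
Let $X$ be uniform on $K$, and let $T$ now denote the $n\times k$ matrix formed by those columns. Then $T\theta$ has the law of $X$ for every unit vector $\theta\in\F^k$. Put $G(x)=\int_0^\infty g(rx)r^{\kappa-1}\,\dd r$. On the one hand,
\[
\vol(K)\,\E G(X)=\int_0^\infty r^{\kappa-1-N}\int_{rK}g(y)\,\dd y\,\dd r=\frac1{N-\kappa}\int_{\F^n}g(y)\|y\|_K^{\kappa-N}\,\dd y.
\]
On the other hand, averaging the identity $\E G(X)=\E G(T\theta)$ over $\theta$ and using polar coordinates in $\F^k$, we get
\[
\E G(X)=\frac1{\kappa\omega_\kappa}\,\E\int_{\F^k}g(Ty)\,\dd y.
\]
For $g(x)=e^{-|x|^2}$ the first expression is finite, while $\int_{\F^k}g(Ty)\,\dd y=\infty$ whenever $T$ has a nontrivial kernel. So $T$ is almost surely injective, and then
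\[
\int_{\F^k}g(Ty)\,\dd y=\det(T^*T)^{-d/2}\int_{T(\F^k)}g.
\]
Thus \eqref{eq:Gr} holds with
\[
\nu(\mathcal B)=\frac{(N-\kappa)\vol(K)}{\kappa\omega_\kappa}\,\E\Big[\det(T^*T)^{-d/2}\,\1_{\{T(\F^k)\in\mathcal B\}}\Big].
\]
The same choice of $g$ shows that $\nu$ is finite.
\end{proof}

\subsection{Comparison and stability}

\begin{proof}[Proof of Theorem \ref{thm:BP} (i) and (ii)]
Let $v(x)=\|x\|_K^{\kappa-N}$. This function is locally integrable, at least $1$ on $K$ and at most $1$ outside $K$.

Integrating the hypothesis of (i) against $\nu$, we obtain $\int_Kfv\le\int_Lfv$, and the left hand side is finite. After subtracting $\int_{K\cap L}fv$, we get
\[
\int_{K\setminus L}f\le\int_{K\setminus L}fv\le\int_{L\setminus K}fv\le\int_{L\setminus K}f,
\]
which proves (i).

For (ii), let $\gamma=k/n$. By Lemma \ref{lm:bath}, for every Borel set $A$,
\begin{equation}\label{eq:bath2}
\int_Av\le\gamma^{-1}\vol(K)^{1-\gamma}\vol(A)^\gamma,
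\end{equation}
with equality for $A=K$. Taking for $A$ the Euclidean unit ball and using \eqref{eq:Gr}, we find
\begin{equation}\label{eq:mass}
\omega_\kappa\,\nu(\Gr_k)\le\gamma^{-1}\vol(K)^{1-\gamma}\omega_N^\gamma.
\end{equation}
Since $\1_K+\1_L=\1_{K\cap L}+\1_{K\cup L}$, the hypothesis gives
\[
2\vol(K\cap H)\le\vol\big((K\cap L)\cap H\big)+\vol\big((K\cup L)\cap H\big)+\e.
\]
We integrate this against $\nu$ to get
\[
2\int_Kv\le\int_{K\cap L}v+\int_{K\cup L}v+\e\,\nu(\Gr_k).
\]
Now apply \eqref{eq:bath2} and \eqref{eq:mass}, and divide by $\gamma^{-1}\vol(K)^{1-\gamma}$. The result is \eqref{eq:stab}.
\end{proof}

\subsection{Counter-examples in the remaining range}

\begin{proof}[Proof of Theorem \ref{thm:BP} (iii)]
We use the standard perturbation argument, as in \cite{BZ,Lut}. The hyperplane problem has a negative answer in $\R^m$ for $m\ge5$ \cite{GKS} and in $\C^m$ for $m\ge4$ \cite{KKZ}. Since $k>k_0$, there are thus symmetric convex bodies $K_0,L_0\subset\F^{k+1}$ such that every central hyperplane section of $K_0$ has volume at most that of the corresponding section of $L_0$, while $\vol(K_0)>\vol(L_0)$. We may assume that $n>k+1$.

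Put $g_0=\|\cdot\|_{L_0}^{-\kappa}-\|\cdot\|_{K_0}^{-\kappa}$. Lemma \ref{lm:bath}, applied in $\F^{k+1}$ with $s=\kappa$ to each of the two bodies, gives $\int_{K_0}g_0<0$. Let $Q\colon\F^n\to\F^{k+1}$ be the projection onto the first $k+1$ coordinates, and let $g_1=g_0\circ Q$. This function is symmetric, homogeneous of degree $-\kappa$ and integrable on $S$. If $Q$ is injective on $H\in\Gr_k$, which is the case for almost every $H$, then $QH$ is a hyperplane of $\F^{k+1}$ and
\[
\int_{S\cap H}g_1=\kappa\big(\vol(H\cap Q^{-1}L_0)-\vol(H\cap Q^{-1}K_0)\big)\ge0.
\]
Let $K_1$ be the product of $K_0$ and the Euclidean unit ball of $\F^{n-k-1}$. Then
\[
\int_Sg_1(x)\|x\|_{K_1}^{\kappa-N}\,\dd x=(N-\kappa)\int_{K_1}g_1<0.
\]

Let $g(x)=\int g_1(Ux)\chi(U)\,\dd U$, where $\chi$ is a smooth probability density on the group of linear isometries of $\F^n$, supported near the identity. Then $g$ is symmetric, homogeneous of degree $-\kappa$ and smooth on $S$. By Fubini's theorem, $\int_{S\cap H}g\ge0$ for \emph{every} $H\in\Gr_k$. Moreover, $g\to g_1$ in $L^1(S)$ as the support of $\chi$ shrinks. We can therefore choose $\chi$, and a symmetric convex body $K$ close to $K_1$ with smooth boundary of positive curvature, so that
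\[
\int_Sg(x)\|x\|_K^{\kappa-N}\,\dd x<0.
\]
For small $t>0$, the formula $\|x\|_{L_t}^{-\kappa}=\|x\|_K^{-\kappa}+tg(x)$ defines a symmetric convex body $L_t$. In polar coordinates,
\[
\vol(L_t\cap H)=\vol(K\cap H)+\frac t\kappa\int_{S\cap H}g\ge\vol(K\cap H),
\]
whereas
\[
\frac{\dd}{\dd t}\Big|_{t=0}\vol(L_t)=\frac1\kappa\int_Sg(x)\|x\|_K^{\kappa-N}\,\dd x<0.
\]
So $K$ and $L=L_t$ have the required properties for small $t>0$.
\end{proof}

\section{Proof of Theorem \ref{thm:max}}

Let $T$ be the matrix given by Theorem \ref{thm:main} for the uniform measure on $K$. Since $n>k_0$, Lemma \ref{lm:Gr} shows that $T$ is almost surely an injective real-linear map from $\R^{d+2}$ to $\R^{dn}$. Put $\mathcal S_t^Tf(x)=\E_\xi f(x+tT\xi)$. By Theorem \ref{thm:main}, for all $x$ and $t$,
\begin{equation}\label{eq:avg}
\mathcal A_tf(x)=\E_T\,\mathcal S^T_tf(x).
\end{equation}

Fix an injective $T$. Every $x$ can be written uniquely as $x'+Ty$, with $x'$ orthogonal to the range of $T$ and $y\in\R^{d+2}$. Then
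\[
\mathcal S^T_tf(x'+Ty)=\mathcal S_t\big[f(x'+T\,\cdot\,)\big](y).
\]
We apply Theorem \ref{thm:sph} with $m=d+2$ for each $x'$ and integrate over $x'$, taking $p$-th powers first in (i) and (iii). The Jacobian of $T$ appears on both sides and cancels. Hence all three inequalities of Theorem \ref{thm:sph} hold for $\mathcal S^T_t$ on $\R^{dn}$, with unchanged constants.

The supremum over $t$ and the $r$-variation are seminorms. So \eqref{eq:avg} gives the pointwise bounds
\[
\sup_t|\mathcal A_tf|\le\E_T\sup_t|\mathcal S_t^Tf|,\qquad V_r(\mathcal A_tf)\le\E_TV_r(\mathcal S^T_tf).
\]
Minkowski's inequality now yields \eqref{eq:max1} and \eqref{eq:max3}.

For \eqref{eq:max2}, by outer regularity we may assume that $E$ is open and has finite measure. For every set $A$ of finite measure and almost every $T$,
\[
\int_A\sup_t\mathcal S^T_t\1_E\le\int_0^\infty\min\big\{\vol(A),\,Cs^{-p_0}\vol(E)\big\}\,\dd s= C'\vol(E)^{1/p_0}\vol(A)^{1-1/p_0},
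\]
where $C'$ depends only on $d$. By \eqref{eq:avg}, the same bound holds for $\int_A\sup_t\mathcal A_t\1_E$. If $A$ is contained in $\{\sup_t\mathcal A_t\1_E>\lambda\}$, it follows that $\vol(A)\le (C'/\lambda)^{p_0}\vol(E)$. Taking the supremum over such $A$ proves \eqref{eq:max2}. \qed

\end{document}
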